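# Convergent Birkhoff normal forms force integrability for quasi-convex tori and area-preserving maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a real analytic Hamiltonian whose Birkhoff normal form at an invariant torus is convergent and quasi-convex is analytically conjugate to that normal form. This holds in every dimension and with no arithmetic condition. It establishes the conjecture of de la Llave and Saprykina in the quasi-convex case, and we show that the conjecture is false in general. We also prove that a real analytic area-preserving map with a convergent nonlinear normal form at an irrational elliptic fixed point is smoothly integrable. Consequently the Birkhoff normal form of the area-preserving Hénon map diverges for every irrational rotation number, and that of the standard map diverges at every KAM circle.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $H(\theta,p)=\omega\cdot p+O_2$ be real analytic near $\mathbb T^d\times\{0\}$. Formal series are power series in $p$ with coefficients real analytic on $\mathbb T^d$, and $O_m$ denotes a series with no terms of degree below $m$. A *formal normalization* is a formal symplectic map $\Psi=(\theta+O_1,\,p+O_2)$ such that
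$$H\circ\Psi=N(p)=\omega\cdot p+\tfrac12\,\Omega p\cdot p+O_3 .$$
One always exists when $\omega$ is Diophantine. The series $N$ is the Birkhoff normal form.

We also consider area-preserving maps $f$ near an irrational elliptic fixed point, with polar coordinates $\theta$ and $I=(x^2+y^2)/2$, or near an invariant circle, where $f=(\theta+2\pi\omega+O_1,\,I+O_2)$. Their normal form is
$$T_N(\theta,I)=(\theta+2\pi N'(I),\,I),\qquad N=\omega I+O_2 .$$

Eliasson asked whether a non-integrable system can have a convergent normal form (see [FF]). Fayad and Krikorian [FK] and Krikorian [K, Question 3] asked whether convergence of $N$ implies analytic integrability at a Diophantine equilibrium. De la Llave and Saprykina [LS] conjectured that it does for tori with $\det\Omega\ne0$.

### Previous results

- Rüssmann [R1, R2] and Bruno [Br] obtained a convergent normalization when $\omega$ is Diophantine and $N$ is a function of $\omega\cdot p$ (for maps, when $N=\omega I$).
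- De la Llave and Saprykina [LS] obtained one when $\omega=0$, $\det\Omega\neq0$, and $N$ is an analytic function of $\Omega p\cdot p$.
- For area-preserving maps with $N''(0)\ne0$, the strongest result is Krikorian's [K]. If $N$ converges and $\omega$ has Diophantine exponent $\tau$, the points of $\{|I|<t\}$ lying on no invariant circle have measure at most $\exp(-t^{-2/(1+\tau)+o(1)})$. Using Pérez-Marco's dichotomy [PM], he deduced that $N$ typically diverges. Specially constructed examples of divergence appear in [Go, F].
- Farré and Fayad [FF] constructed non-integrable Hamiltonians with $d\ge3$ and convergent $N$. Their $\Omega$ is degenerate.

### New results

**Theorem A.** *Let $d\ge2$ and $\omega\in\mathbb R^d$. Suppose that $H$ has a formal normalization $\Psi$ with convergent $N$, and that either*

*(i) $\Omega$ is definite on $\omega^\perp$ (quasi-convexity), or*

*(ii) $\omega=0$ and $\det\Omega\ne0$.*

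*Then the formal actions $p\circ\Psi^{-1}$ converge, and a real analytic symplectic map tangent to the identity conjugates $H$ to $N$.*

**Theorem B.** *Let $f$ be a real analytic area-preserving map with an elliptic fixed point of irrational rotation number $\omega$. Suppose that $N$ converges and $N\ne\omega I$. Then $f$ has a $C^\infty$ first integral $I+o(I)$ that is real analytic off the fixed point, and $f$ is conjugate to $T_N$ by a $C^\infty$ area-preserving local diffeomorphism.*

Together with [R2], this shows that at a Diophantine elliptic fixed point convergence of $N$ always implies smooth integrability, with no non-degeneracy assumption.

**Corollary C.** *In each of the following real analytic settings, convergence of $N$ implies that a convergent normalization exists:*

*(a) an area-preserving map that is formally normalizable at an invariant circle, with $N''(0)\neq0$;*

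*(b) an irrational elliptic fixed point of an odd area-preserving map, with $N''(0)\ne0$;*

*(c) a non-resonant elliptic equilibrium of a Hamiltonian on $\mathbb R^{2d}$, $d\ge2$, that is even in each pair $(x_j,y_j)$, with $\Omega$ definite on $\omega^\perp$.*

Part (a) answers Krikorian's question for twist maps of the annulus.

**Corollary D.** *(a) For every irrational $\omega$, the normal form at the origin of the Hénon map $(x,y)\mapsto(2x\cos2\pi\omega+x^2-y,\;x)$ diverges.*

*(b) For every $\lambda\ne0$, the normal form of the standard map $(x,y)\mapsto(x+y+\lambda\sin x,\;y+\lambda\sin x)$ diverges at every analytic invariant graph on which the dynamics is analytically conjugate to a Diophantine rotation.*

**Proposition E.** *For every $d\ge3$ and every Diophantine $\omega$ there is an $H$ with no convergent normalization, such that $N$ is a polynomial and $\Omega$ is non-degenerate both on $\mathbb R^d$ and on $\omega^\perp$.*

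We do not decide whether the conjugacy in Theorem B can be analytic at the fixed point itself, except in the setting of Corollary C(b). We also leave open equilibria of flows without symmetry, and tori with $d=2$, $\omega\neq0$ and $\Omega|_{\omega^\perp}=0$.

### Method

Write $H=N+R$. The terms of the normal form that are quadratic in $R$ have poles at the resonances. For convex $N$, after taking a flux through a level set, all these poles contribute with the same sign. They cannot cancel, so convergence of $N$ forces the resonant part of $R$ to have size $|R|^{3/2}$. This is enough for an order-raising iteration of the type used in [R1, LS]. The iteration loses analyticity in $\theta$, which we recover from the twist.

At a fixed point, resonances at negative action contribute with both signs. There we first prove a quasi-analyticity statement for the energy of complex invariant tori, and then use positivity only at positive action. Quasi-analyticity in complex frequencies is studied in [MS, CMSS, GS], and its relevance to this problem is pointed out in [K].

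## 2. Proof of Theorem A

Put $\{f,g\}=f_p\cdot g_\theta-f_\theta\cdot g_p$ and $D_Gf=\{f,G\}$. We write $f_k$ for Fourier coefficients, $\langle f\rangle$ for the mean in $\theta$, and $|k|=\sum|k_j|$.

We treat case (i) first. Replacing $H$ by $\pm H+\Lambda H^2$ with $\Lambda$ large does not change the normalizing maps, so we may assume $\Omega>0$. In §§2.1–2.2 the constants $C,c>0$ depend only on $N$.

### 2.1. Adapted polar coordinates

Let $h=N-\omega\cdot p$, and expand $h\circ(\nabla h)^{-1}=\sum_{j\ge2}g_j$ in homogeneous polynomials. Let $\Sigma$ be the real ellipsoid $2g_2(\xi)=\Omega^{-1}\xi\cdot\xi=1$. For $\xi\in\Sigma$ and small complex $t$, define $a=1+O(t)$, $s$ and $P$ by
$$a=\Big(1+2\sum_{j\ge3}g_j(\xi)(ta)^{j-2}\Big)^{-1/2},\qquad s=ta,\qquad P(t,\xi)=(\nabla h)^{-1}(s\xi).$$
Then
$$h(P)=t^2/2,\qquad \nabla N(P)=\omega+s\xi. \tag{1}$$
For $t>0$, the substitution $p=P(t,\xi)$ gives coordinates in which $dp=t^{d-1}J(t,\xi)\,dt\,d\xi$, with $J$ analytic and $J(0,\xi)>0$. Differentiating (1) gives
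$$\partial_{p_j}=a\,\xi_j\,\partial_t+\frac1{ta}\sum_l(\partial_j\partial_lN)(P)\,Y_l,\qquad Y_l=\partial_{\xi_l}-(\Omega^{-1}\xi)_l\;\xi\cdot\partial_\xi. \tag{2}$$
The fields $Y_l$ are tangent to $\Sigma$ and raise polynomial degrees by at most one.

Fix $\rho_*<1$ such that, for $|t|\le3\rho_*$, all these functions are holomorphic and $|\partial_ts-1|\le1/10$, and such that $aJ\ge c$ when $t$ is also real.

For a polynomial $f$ of degree at most $D$, where $D\ge1$, and for $k\in\mathbb Z^d\setminus\{0\}$, the supremum norm on $\Sigma$ satisfies
$$|Y_lf|_\Sigma\le CD|f|_\Sigma,\qquad |f|_\Sigma\le CD^d\!\int_\Sigma|k\cdot\xi|\,|f|\,d\xi,\qquad |f|_\Sigma\le C^D\!\!\sup_{|k\cdot\xi|\ge c|k|}\!|f|. \tag{3}$$
The first is Bernstein's inequality on great circles. It implies $|f|\ge\frac12|f|_\Sigma$ on a cap of radius $c/D$, and the integral of $|k\cdot\xi|$ over such a cap is at least $cD^{-d}$. This gives the second. The third follows from the bound for a trigonometric polynomial of degree $D$ by $C^D$ times its supremum on an arc of fixed length, applied on great circles through a maximum point of $k\cdot\xi$.

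We will truncate in $t$, so we must enlarge the class of series. Let $\mathcal E$ be the algebra of formal series $\sum_{n\ge0}f^{(n)}(\theta,\xi)t^n$ in which $f^{(n)}$ is a polynomial on $\Sigma$ of degree at most $7n$ with coefficients analytic in $\theta$. Let $\mathcal L$ be the subspace of series starting at $n=2$ and having degrees at most $7n-8$. The symbol $O_m$ now refers to powers of $t$.

The series with degrees at most $3n$ form an algebra containing $t\xi$ and $g_j(\xi)t^{j-2}$ for $j\ge3$. It therefore contains $a^{\pm1}$ and $P$. So substituting $p=P$ embeds the series in $p$, which we call *ordinary*, into $\mathcal E$. Those that are $O_2$ land in $\mathcal L$.

By (2), $\partial_{p_j}$ sends $t^nf$ with $\deg f\le D$ to a series whose $t^{n-1+i}$ coefficient has degree at most $D+1+3i$. Consequently
$$\{\mathcal L,\mathcal L\}\subset\mathcal L,\qquad\{\mathcal E,\mathcal L\}\subset\mathcal E,\qquad\{O_m,O_n\}\subset O_{m+n-1}.$$
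By the Campbell–Hausdorff formula, the operators $e^{D_F}$ with $F\in\mathcal L$ form a group. They preserve products and brackets.

For $\rho\le\rho_*$ define the submultiplicative norm
$$\|f\|_{\rho,\sigma}=\sum_{k,n}|f^{(n)}_k|_\Sigma\,\rho^ne^{\sigma|k|}.$$
By (2) and (3), the gradient in $(\theta,p)$ of any $f\in\mathcal E$ satisfies
$$\|\nabla f\|_{\rho-\delta,\sigma-\delta}\le C\delta^{-1}\|f\|_{\rho,\sigma}. \tag{4}$$
Iterating (4) bounds the derivatives of order $n$ of an ordinary series of finite norm by $(\mathrm{const}\cdot n)^n$. Thus *an ordinary series is analytic near $\mathbb T^d\times\{0\}$ if and only if its norm is finite for some $\rho,\sigma>0$.*

**Lemma 1.** *Suppose that $e^{D_F}N=N+R$ with $F\in\mathcal L$ and $R=O_m$. Then $D_FN=O_m$ and $F-\langle F\rangle=O_{m-1}$. Moreover, $F$ can be replaced by an element of $\mathcal L$ that is $O_{m-1}$, without changing $R$.*

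*Proof.* The series $R$ is the image of $D_FN$ under $1+D_F/2!+D_F^2/3!+\cdots$, and $D_F$ raises orders. Hence $D_FN=O_m$. Its $k$-th Fourier coefficient is $i(k\cdot\omega+s\,k\cdot\xi)F_k$. For $k\ne0$ and almost every $\xi$, the first factor vanishes to order at most one at $t=0$, so $F_k=O_{m-1}$.

The operator $e^{-D_{\langle F\rangle}}$ fixes $N$. The series that are $O_{m-1}$ form an ideal of $\mathcal L$, so the generator of $e^{D_F}e^{-D_{\langle F\rangle}}$ is $O_{m-1}$. ∎

**Lemma 2.** *Fix $\xi\in\Sigma$, $b\in\mathbb R$ and $\rho\le\rho_*$. Let $\phi=\sum_{n\ge1}\phi_nt^n$ with $|\phi|_\rho:=\sum|\phi_n|\rho^n<\infty$. Then*
$$[t^n]\,\frac{\phi}{s-b}=-\frac{\phi(z)}{\partial_ts(z)}\,z^{-n-1}+O\big(|\phi|_\rho\,\rho^{-n-1}\big),$$
*with a uniform constant. Here $z$ is the real solution of $s(z)=b$ with $0<|z|\le\rho$. The first term is omitted if there is no such solution.*

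*Proof.* If $b\notin s([-3\rho_*,3\rho_*])$, then $|s-b|\ge\rho_*/2$ on $|t|\le2\rho_*$, and the claim follows. Otherwise $b=s(z)$ for a real $z$, and $\phi/(s-b)=\psi/(t-z)$ with $|\psi|_\rho\le C|\phi|_\rho$. If $|z|>\rho$, the coefficient is $-\sum_{j\le n}\psi_jz^{j-n-1}$. If $|z|\le\rho$, then
$$\frac{\psi}{t-z}=\frac{\psi(z)}{t-z}+\sum_nt^n\sum_{j>n}\psi_jz^{j-n-1},$$
where $\psi(z)=\phi(z)/\partial_ts(z)$, which vanishes if $z=0$. Both sums over $j$ are bounded by $|\psi|_\rho\rho^{-n-1}$. ∎

### 2.2. The positivity estimate

**Proposition 3.** *Let $m\ge30$, $0<\sigma\le\rho\le\rho_*$ and $\sigma\le1/m$. Suppose that $N+R=e^{D_F}N$ with $F\in\mathcal L$ real, that $R=O_m$, and that $\|R\|_{\rho,\sigma}\le\epsilon\le1$. Then there are an integer $M\in[6m/5,\,5m/4]$ and a real $G\in\mathcal L$, with $G=O_{m-1}$, such that*
$$e^{-D_G}(N+R)=N+O_M,\qquad\|G\|_{\rho,\sigma/3}\le C\sigma^{-2d-2}\epsilon^{3/4}.$$

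*Proof.* By Lemma 1 we may take $F=O_{m-1}$, so that $D_F$ raises orders by $m-2$. Expanding the exponential gives
$$D_FN=R+O_{2m-2},\qquad R=D_FN+\tfrac12\{R,F\}+O_{3m-4}. \tag{5}$$
Put $V=\langle R\,F_\theta\rangle$. Integration by parts gives $\langle\{R,F\}\rangle=\operatorname{div}_pV$. Since $\langle D_FN\rangle=0$, we obtain
$$\operatorname{div}_pV=2\langle R\rangle+O_{3m-4}. \tag{6}$$

*The flux.* Put $U_k=i(k\cdot\xi)F_k$ and
$$W(t)=\int_\Sigma aJ\,\xi\cdot V\,d\xi=\int_\Sigma aJ\sum_{k\ne0}R_{-k}U_k\,d\xi .$$
Since $\nabla_pt=a\xi$, the divergence theorem, applied term by term, gives
$$\partial_t(t^{d-1}W)=t^{d-1}\int_\Sigma J\operatorname{div}_pV\,d\xi.$$
Let $\ell=\lfloor(3m-3)/2\rfloor$, so that $2\ell-1\le3m-4$. By (6),
$$\big|[t^{2\ell-1}]W\big|\le C\epsilon\rho^{-2\ell}. \tag{7}$$

*The sign.* Discard the null set of $\xi$ for which some $k\cdot\xi$ with $k\neq0$ vanishes, and put $b_k=-k\cdot\omega/(k\cdot\xi)$. By (1) and (5),
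$$U_k=\frac{R_k}{s-b_k}+O_{2m-3}. \tag{8}$$
Let $z_k(\xi)$ be the root given by Lemma 2 for $b=b_k$, and set
$$c_k=R_k(z_k,\xi),\qquad\beta_k=|c_k|\,(\rho/|z_k|)^\ell .$$
When there is no root, all expressions containing $c_k$ are taken to be zero.

By (8), the series $aJR_{-k}U_k$ and $aJR_{-k}R_k/(s-b_k)$ have the same coefficient of $t^{2\ell-1}$. Since $R$ and $z_k$ are real, $R_{-k}(z_k,\xi)=\bar c_k$. By Lemma 2 this coefficient is
$$-\frac{aJ}{\partial_ts}(z_k,\xi)\;|c_k|^2\,z_k^{-2\ell}+O\big(|R_k|_\rho^2\,\rho^{-2\ell}\big).$$
The main terms all have the same sign, and the errors sum to at most $C\epsilon^2\rho^{-2\ell}$. Comparing with (7) gives
$$\sum_{k\ne0}\int_\Sigma\beta_k^2\,d\xi\le C\epsilon. \tag{9}$$

*Interpolation.* Since $R=O_m$, we also have $|c_k|(\rho/|z_k|)^m\le\epsilon e^{-\sigma|k|}$. Let $M=\lfloor(m+\ell)/2\rfloor$, which lies in $[6m/5,\,5m/4]$. For $n<M$,
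$$|c_k|\,(\rho/|z_k|)^{n+1}\le\big(\beta_k\,\epsilon\,e^{-\sigma|k|}\big)^{1/2}.$$
Combining this with (8), Lemma 2, (9) and Hölder's inequality gives
$$\rho^{n+1}\int_\Sigma|k\cdot\xi|\,|F_k^{(n)}|\,d\xi\le C\epsilon^{3/4}e^{-\sigma|k|/2}\qquad(n<M).$$
Define $G=\sum_{n<M}(F^{(n)}-\langle F^{(n)}\rangle)t^n$. The second inequality in (3) yields
$$\|G\|_{\rho,\sigma/3}\le Cm^{d+1}\rho^{-1}\sigma^{-d}\epsilon^{3/4}\le C\sigma^{-2d-2}\epsilon^{3/4}.$$
Finally, $D_GN=R+O_M$ by (5), and $D_G$ raises orders by $m-2$. Hence $e^{-D_G}(N+R)=N+O_M$. ∎

### 2.3. Iteration

Put $\kappa=4d+8$ and $m_0=20\kappa$. The formal normalization is the time-one map of an ordinary formal Hamiltonian $F_0=O_2$. Indeed, its logarithm is a symplectic vector field vanishing on the zero section, and such a field is Hamiltonian. Thus $H=e^{D_{F_0}}N$. After composing $H$ with the time-one map of a Taylor polynomial of $F_0$, and renaming $F_0$, we may also assume that $H=N+R_0$ with $R_0=O_{m_0}$.

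For small $\sigma_0$, set
$$\sigma_j=4^{-j}\sigma_0,\qquad\rho_0=\sigma_0^{1/2},\qquad\rho_{j+1}=(\rho_j-\sigma_j)\,\sigma_{j+1}^{\kappa/m_{j+1}},$$
where $m_{j+1}$ is the integer $M$ associated with $m_j$. Then $m_j\le1/\sigma_j$. Since $m_j\ge(6/5)^jm_0$, we also have
$$\rho_j\ge c\,\sigma_0^{1/2+5\kappa/m_0}-2\sigma_0=c\,\sigma_0^{3/4}-2\sigma_0\ge2\sigma_0 .$$

We construct $\mathcal U_j=e^{-D_{G_{j-1}}}\cdots e^{-D_{G_0}}$ such that
$$\mathcal U_jH=N+R_j,\qquad R_j=O_{m_j},\qquad\|R_j\|_{\rho_j,\sigma_j}\le\sigma_j^\kappa .$$
This holds for $j=0$ because $\|R_0\|_{\rho_0,\sigma_0}=O(\sigma_0^{10\kappa})$.

Given $R_j$, Proposition 3 provides $G_j$ with $\|G_j\|_{\rho_j,\sigma_j/3}\le C\sigma_j^{d+4}\le\sigma_j^4$. Apply (4) once to $G_j$ with loss $\sigma_j/24$, and then $n$ times with loss $\sigma_j/(24n)$. This gives
$$\|D_{G_j}^nf\|_{\rho_j-\sigma_j,\sigma_{j+1}}\le(Cn\sigma_j^2)^n\|f\|_{\rho_j,\sigma_j},$$
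and therefore
$$\|e^{-D_{G_j}}f-f\|_{\rho_j-\sigma_j,\,\sigma_{j+1}}\le\sigma_j\|f\|_{\rho_j,\sigma_j}\qquad(f\in\mathcal E). \tag{10}$$
In particular $\|R_{j+1}\|_{\rho_j-\sigma_j,\sigma_{j+1}}\le1$. As $R_{j+1}=O_{m_{j+1}}$, shrinking the radius to $\rho_{j+1}$ gains the required factor $\sigma_{j+1}^\kappa$.

The operators $\mathcal U_j$ converge formally to an element $\mathcal U$ of our group, and $\mathcal UH=N$. Let $f$ be one of the functions $p_l$ or $e^{i\theta_l}$. By (10), the norms $\|\mathcal U_jf\|_{2\sigma_0,\sigma_j}$ are bounded. Since $\mathcal U_{j+1}f-\mathcal U_jf=O_{m_j-2}$,
$$\|\mathcal U_{j+1}f-\mathcal U_jf\|_{\sigma_0,\sigma_{j+1}}\le C2^{-m_j}.$$
Hence $\mathcal Uf$ is smooth in real $\theta$ and holomorphic in $|t|<\sigma_0$, with bounds uniform in $\xi$. For small $t$ these functions are the coordinates of a map
$$\Phi(\theta,t,\xi)=(\Theta,\mathcal I)=(\theta,0)+O(|t|).$$
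For every ordinary series $f$ we have $\mathcal Uf=f\circ\Phi$, as series in $t$.

### 2.4. Recovering analyticity

**Lemma 4.** *Let $u$ be holomorphic in a disc of radius $r$ with real centre, and suppose that $|u(t)|\le Be^{-\lambda|\operatorname{Im}t|}$ with $\lambda\ge0$. Then $|u|\le Be^{-c\lambda r}$ on the concentric disc of radius $r/2$, where $c>0$ is absolute.*

*Proof.* Bound the subharmonic function $\log|u|$ by its Poisson integral. ∎

For $f=p_l$ or $e^{i\theta_l}$ we have
$$\nabla N(P)\cdot\partial_\theta(f\circ\Phi)=\{\mathcal UH,\mathcal Uf\}=\{H,f\}\circ\Phi .$$
Both sides are holomorphic in $t$, so this formal identity is a true one. For small real $t$, it says that $\Phi$ maps the linear flow of frequency $\nabla N(P)$ to the flow $\phi_H$ of $H$. Taking Fourier coefficients at times $\pm1$ gives
$$(f\circ\Phi)_k\;e^{\pm i(k\cdot\omega+s\,k\cdot\xi)}=(f\circ\phi_H^{\pm1}\circ\Phi)_k .$$
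This identity extends to a complex disc in $t$, on which the right side is bounded uniformly in $k$ and $\xi$. Since $|\operatorname{Im}s|\ge0.9\,|\operatorname{Im}t|$, Lemma 4 and Cauchy's inequality give
$$|(\mathcal Uf)^{(n)}_k(\xi)|\le C^{n+1}e^{-c|k\cdot\xi|}.$$
These coefficients are polynomials of degree at most $7n$. The third inequality in (3) improves the bound to $C^{n+1}e^{-c|k|}$ on all of $\Sigma$, with new constants. So $\Phi$ is holomorphic and bounded in $(\theta,t)$ on a complex neighbourhood of $\mathbb T^d\times\{0\}$, uniformly in $\xi$.

It remains to return to ordinary series. Let $A=e^{D_{F_0}}p=p\circ\Psi^{-1}$. The operator $\mathcal Ue^{D_{F_0}}$ fixes $N$. By Lemma 1 its generator is independent of $\theta$, so it also fixes $p$. This means that $A\circ\Phi=P$.

Since $\Psi$ is exact, the solution $I$ of $A(\theta,I)=p$ has the form $I=p+S_\theta(\theta,p)$, where $S=O_2$ is an ordinary series of mean zero. Hence $\mathcal I=P+S_\theta(\Theta,P)$. Inverting the analytic map $\theta\mapsto\Theta$ for small $t$ shows that $S_\theta$ has finite norm. Therefore $S$ and $A$ converge.

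The generating function $p\cdot\theta+S$ now defines an analytic symplectic map $\chi$, tangent to the identity, with $A\circ\chi=p$. Since $H=N(A)$, we get $H\circ\chi=N$. This proves case (i).

**Case (ii).** Let $\Sigma$ be the unit sphere, $s=t$, and $P=(\nabla N)^{-1}(t\xi)$. Formula (2) becomes
$$\partial_{p_j}=\sum_l(\partial_j\partial_lN)(P)\,(\xi_l\partial_t+t^{-1}Y_l),\qquad Y_l=\partial_{\xi_l}-\xi_l\,\xi\cdot\partial_\xi,$$
which has the same degree properties. All the $b_k$ vanish, so all the $c_k$ vanish and (9) is trivial. The rest of the proof is unchanged. ∎

### 2.5. Proof of Proposition E

We modify the examples of [FF]. Let
$$N_0=\omega\cdot p+p_1p_3+\tfrac12\sum_{j\ge4}p_j^2,\qquad H_0=N_0+p_3^2\sum_{k\in\mathbb Z^2\setminus\{0\}}e^{-|k|}e^{i(k_1\theta_1+k_2\theta_2)}.$$
The unique formal solution of mean zero of $H_0(\theta,p+S_\theta)=N(p)$ has $N=N_0$ and
$$S_k=\frac{i\,p_3^2\,e^{-|k|}}{k_1(\omega_1+p_3)+k_2\omega_2}.$$
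The poles of these functions accumulate at $p_3=0$, so no normalization converges. The same holds for $H=H_0+H_0^2/2$. Its normal form has quadratic part $p_1p_3+\frac12\sum_{j\ge4}p_j^2+\frac12(\omega\cdot p)^2$. Since $\omega_2\ne0$, this form is non-degenerate on $\mathbb R^d$ and on $\omega^\perp$. ∎

## 3. Maps and symmetric equilibria

We use the standard suspension construction.

**Lemma 5.** *Let $f$ be a real analytic area-preserving map near an elliptic fixed point or an invariant circle, as in §1. In suitable analytic area-preserving coordinates, $f$ is the time-$2\pi$ map of a real analytic Hamiltonian $K=\omega I+(\text{higher order terms})$ that is $2\pi$-periodic in the time $\tau$.*

*Proof.* The mapping torus of $f$ is a real analytic manifold fibred over $\mathbb T$, and its suspension flow preserves an area form on the fibres. It carries an analytic Riemannian metric, by Grauert's embedding theorem [Gr]. The fibrewise normal exponential map gives analytic fibre coordinates $(x,y)$ near the suspended point or circle, with $x=\theta$ in the second case. Choose them so that the linearized flow at the point, or the flow on the circle, is uniform rotation with speed $\omega$.

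If the area form is $\varrho\,dx\wedge dy$, replace $y$ by $\int_0^y\varrho\,dy$. The flow now preserves the standard area form. It is Hamiltonian because it has an invariant point or circle. ∎

We write $E$ for the variable conjugate to $\tau$.

**Proof of Corollary C.** (a) Let $\Psi$ formally conjugate $f$ to $T_N$. Then $\Psi_\tau=\phi_K^\tau\circ\Psi\circ\phi_N^{-\tau}$ is $2\pi$-periodic in $\tau$. Together with $E\mapsto E+N-K\circ\Psi_\tau$, it formally normalizes $E+K$ to the quasi-convex function $E+N(I)$.

By Theorem A, the series $A=I\circ\Psi^{-1}$ converges. As in §2.4, there is an analytic area-preserving $\chi$ with $A\circ\chi=I$. The map $\Psi^{-1}\circ\chi$ preserves area and $I$, so it commutes with $T_N$. Hence $\chi$ conjugates $f$ to $T_N$.

(b), (c) The functions $x_j^2$, $x_jy_j$, $y_j^2$ are analytic in action-angle variables across $I=0$. So a symmetric Hamiltonian, or an odd map, lifts to an analytic one near $\mathbb T^d\times\{0\}$. The formal normalization can be chosen symmetric, and then it lifts too.

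By Theorem A or part (a), the formal actions $A_j$ converge in $(\theta,I)$. Their homogeneous parts of degree $2n$ in $(x,y)$ are therefore bounded by $C^n$ on the real unit ball, so the $A_j$ converge in $(x,y)$. By Vey's theorem [V] (see also [It]), commuting analytic functions $A_j=I_j+\cdots$ become functions of $I_1,\dots,I_d$ in suitable analytic symplectic coordinates. These coordinates normalize the system. ∎

## 4. Proof of Theorem B

Let $K$ be given by Lemma 5, written in polar coordinates as $K(\theta,\tau,I)$. Replacing $f$ by $f^{-1}$ if necessary, we may assume that
$$N'(I)=\omega+bI^\ell+\cdots,\qquad b>0,\quad\ell\ge1.$$

### 4.1. Complex invariant tori

For complex $p$, consider the Hamilton–Jacobi equation
$$S_\tau+K(\theta,\tau,p+S_\theta)=\alpha,\qquad S:\mathbb T^2\to\mathbb C,\quad\alpha\in\mathbb C. \tag{11}$$
In this subsection $K$ need not be real. Suppose that $K=N_1(I)+R$ is holomorphic for $|I-p|<\varrho$, with $|N_1''|\le C$. Suppose also that $\|R(\cdot,I)\|\le\epsilon$ there, in a norm $\|u\|=\sum|u_k|e^{\sigma|k|}$ with $\sigma>0$. Put $\nu=N_1'(p)$, let $0<\eta\le|\operatorname{Im}\nu|$, and define
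$$Q(u)=N_1(p+u)-N_1(p)-\nu u+R(\cdot,p+u).$$
In terms of $u=S_\theta$, equation (11) is equivalent to
$$u=-\mathcal M_\nu Q(u),\qquad\alpha=N_1(p)+\langle Q(u)\rangle. \tag{12}$$
Here $\mathcal M_\nu$ is the Fourier multiplier $1/(\nu+k_2/k_1)$, taken to be $0$ when $k_1=0$. Its norm is at most $1/\eta$, both for $\|\cdot\|$ and on $L^2$. Assume that, for a small constant $c$,
$$\epsilon\le c\,\eta\min(\eta,\varrho). \tag{13}$$

*Existence.* On the ball $\|u\|\le4\epsilon/\eta$, the map $Q$ is bounded by $3\epsilon$ and has Lipschitz constant at most $C(\epsilon/\eta+\epsilon/\varrho)\le\eta/2$. So (12) has a solution in this ball, depending holomorphically on $p$ and on any holomorphic parameters. We call its energy $\alpha_K(p)$. It satisfies $|\alpha_K(p)-N_1(p)|\le3\epsilon$.

*Uniqueness.* The same Lipschitz estimate in $L^2$ shows that $u$ and $\alpha$ are unique among $C^1$ solutions with $\sup|S_\theta|\le4c\min(\eta,\varrho)$. In particular, the different splittings and domains used below give the same $\alpha_K$.

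*Invariance.* Let $E+K'=(E+K)\circ\phi$, where $\phi$ is a holomorphic Hamiltonian map preserving $\tau$. A solution $S'$ for $K'$ defines a Lagrangian graph $(I,E)=(p,-\alpha)+dS'$ over a complex strip, contained in $\{E+K'=0\}$. Suppose that $\phi$ moves points by much less than the width of the strip. Then the image of this graph contains a graph over $\mathbb T^2$. Since $\phi$ is exact, it is the graph of a closed form with the same periods. Thus $\alpha_K(p)=\alpha_{K'}(p)$, provided the new solution lies in the uniqueness class.

### 4.2. Quasi-analyticity

We introduce a frequency counterterm, as is usual in KAM theory (see [EFK]). Let $B(p,\mu)=\mu p+\sum_{n\ge2}B_n(\mu)p^n$ be the normal form of $K_\mu=K+(\mu-\omega)I$, for $\mu\in\mathbb C\setminus\mathbb Q$. Normalizing the terms of degree less than $q$ in $(x,y)$ requires only the divisors $k_1\mu+k_2$ with $|k_1|<q$. So each $B_n$ is meromorphic on $\mathbb C$, with rational poles.

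Solve $\partial_pB(p,\mu)=\nu$ formally for $\mu$:
$$\hat\mu(p,\nu)=\nu+\sum_{n\ge1}\mu_n(\nu)p^n .$$
Each $\mu_n$ is again meromorphic with rational poles. As formal series in $p$,
$$\hat\mu(p,N'(p))=\omega. \tag{14}$$

**Lemma 6.** *Let $q\ge20$, and let $\nu_0\in\mathbb R$ satisfy $j\nu_0\notin\mathbb Z$ for $1\le j<q$. Then for all non-real $\nu$ in some neighbourhood of $\nu_0$, and all $n\ge1$,*
$$|\mu_n(\nu)|\le|\operatorname{Im}\nu|^{-10n/q}.$$

*Proof.* A change of variables depending holomorphically on $\mu$ near $\nu_0$ gives $K_\mu=N_q(I,\mu)+O(|I|^{q/2})$, where $N_q$ is a truncation of $B$. Let $\mu=m(p,\tilde\nu)$ be the holomorphic solution of $\partial_pN_q(p,\mu)=\tilde\nu$ near $(0,\nu_0)$. Put $\eta=|\operatorname{Im}\nu|$, and consider the region
$$0<|p|<2\eta^{10/q},\qquad|\tilde\nu-\nu|<\eta/2 .$$
For small $\eta$, condition (13) holds there with $\varrho=|p|/2$, with $\epsilon=C|p|^{q/2}$, and with $\eta/2$ in place of $\eta$. Hence
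$$\alpha_{K_\mu}(p)=N_q(p,\mu)+Z(p,\tilde\nu),\qquad|Z|\le C|p|^{q/2}\le C\eta^5 .$$
Changing the branch of $\sqrt I$ only translates $\theta$ by $\pi$. So $Z$ is single-valued, and it extends holomorphically to $p=0$.

For fixed non-real $\mu$ we can normalize further, to any degree $q'>q$. This moves $\theta$ by $O(|p|^{q/2-1})$ and $I$ by $O(|p|^{q/2})$. By invariance, $\alpha_{K_\mu}(p)=N_{q'}(p,\mu)+O(|p|^{q'/2})$ as $p\to0$. So the Taylor series of $\alpha_{K_\mu}$ is $B(\cdot,\mu)$.

The equation $\partial_p\alpha_{K_\mu}(p)=\nu$, with the derivative taken at fixed $\mu$, reads
$$\tilde\nu+Z_p+(\partial_p^2N_q)\,Z_{\tilde\nu}=\nu. \tag{15}$$
For $|p|\le\eta^{10/q}$ and $|\tilde\nu-\nu|\le\eta/4$, Cauchy's inequalities show that the terms containing $Z$ are $O(\eta^4)$. By Rouché's theorem, (15) has a unique solution $\tilde\nu(p)$ there, and it is holomorphic in $p$. The function $m(p,\tilde\nu(p))$ has Taylor series $\hat\mu(p,\nu)$, and it stays within distance $1$ of $\nu_0$ on $|p|\le\eta^{10/q}$. Cauchy's inequality finishes the proof. ∎

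**Proposition 7.** *Let $q\ge40\ell$, and use coordinates in which $K$ is normalized in degrees less than $q$. Then $\alpha_K(p)=N(p)$ for all sufficiently small $p$ in any closed subsector of $0<\arg p<\pi/\ell$.*

*Proof.* Write $N'(p)=\omega+z$ with $z=\zeta^\ell$, where $\zeta=b^{1/\ell}p+\cdots$ is a holomorphic coordinate. This uses the convergence of $N$. Set
$$F_n=z+\sum_{j=1}^n\mu_j(\omega+z)p^j .$$
By (14), $F_n=O(\zeta^{n+1})$. Lemma 6 with $\nu_0=\omega$ gives
$$|\mu_j(\omega+z)p^j|\le\big(C|\zeta|\,|\operatorname{Im}z|^{-1/(4\ell)}\big)^j. \tag{16}$$
On a small disc $\Delta=\{|z-ir|<r\}$ we have $\operatorname{Im}z\ge|z|^2$, so the right side of (16) is at most $(C|\zeta|^{1/2})^j$. Taking the principal root $\zeta=z^{1/\ell}$, we see that $F_n$ converges on $\Delta$ to a bounded holomorphic function $F$. We will show that $F=0$.

*Clearing the poles.* By Lemma 6, the pole of $\mu_j$ at a rational number with reduced denominator $q'\ge20$ has order at most $\lfloor10j/q'\rfloor$. The function
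$$\Pi_n=\prod_{j=1}^{10n}\sin\pi j(\omega+z)$$
vanishes there to order $\lfloor10n/q'\rfloor$. Since $\omega$ is irrational, $\Pi_nF_n$ is holomorphic in $\zeta$ on a disc independent of $n$.

On $|\zeta|=n^{-1/\ell}$, with $n$ large, we have $|\Pi_n|\le C^n$, and (16) gives $|F_n|\le(n+1)|\sin\arg z|^{-n}$. As $\log|\sin|$ is integrable, the Poisson bound for $\log|\Pi_nF_n|$ gives $|\Pi_nF_n|\le C^n$ on the disc of half that radius. By Schwarz's lemma, for some $C_1\ge2$,
$$|\Pi_nF_n|\le\big(C_1n^{1/\ell}|\zeta|\big)^n\qquad\text{for }|\zeta|\le\tfrac12n^{-1/\ell}. \tag{17}$$

*A lower bound for $\Pi_n$.* Fix $\gamma>0$ with $2^{11}C_1\gamma^{1/\ell}\le e^{-2}$. Let $z\to0$ with $\arg z\to\varphi\in(0,\pi)$, and take $n=\lfloor\gamma/|z|\rfloor$. The points $(j/n,\ j\omega\bmod1)$ become equidistributed, so
$$\frac1n\log|\Pi_n|\longrightarrow\int_0^{10}\!\!\int_0^1\log\big|\sin\pi(x+\gamma ue^{i\varphi})\big|\,dx\,du\;\ge\;-10\log2 .$$
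Indeed, the integrand is continuous for $u\ge\delta>0$. The terms with $j\le\delta n$ contribute $O(\delta|\log\delta|)$, because $|\sin\pi j(\omega+z)|\ge j\operatorname{Im}z$. The final inequality follows from $\int_0^1\log|\sin\pi(x+iy)|\,dx=\pi|y|-\log2$.

With (17), this gives $|F_n|\le e^{-2n}$ eventually. By (16), $F-F_n$ is smaller still. Thus in every closed subsector of the upper half-plane,
$$|F(z)|\le e^{-\gamma/|z|}\qquad\text{for }|z|\text{ small}. \tag{18}$$
The constant $\gamma$ does not depend on the subsector.

*Vanishing.* In the variable $w=-1/z$, the function $F$ is bounded on the half-plane $\operatorname{Im}w>1/(2r)$. Given $\Lambda>0$, choose a small $\varphi>0$ with $\Lambda\sin\varphi<\gamma$. By (18), $e^{-i\Lambda w}F$ is bounded on the boundary of the region
$$\{\varphi<\arg w<\pi-\varphi,\ \operatorname{Im}w>1/r\}.$$
The opening is less than $\pi$, so by the Phragmén–Lindelöf principle it is bounded inside. Hence $F$ decays faster than every exponential along the imaginary $w$-axis. A bounded holomorphic function on a half-plane with this property is zero.

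We have shown that $\hat\mu(p,N'(p))=\omega$ as a convergent sum, for $p$ as in the statement. Such $p$ satisfy $|p|\le|\operatorname{Im}N'(p)|^{10/q}$. By the proof of Lemma 6, the sum is therefore a value of $\mu$ for which $\partial_p\alpha_{K_\mu}(p)=N'(p)$. Thus $\alpha_K'=N'$. Both $\alpha_K$ and $N$ tend to $0$ at the vertex of the sector, so they are equal. ∎

### 4.3. Removing the resonances at positive action

Fix a large $\kappa$, and apply Proposition 7 with $q\ge\max(40\ell,4\kappa+2)$. Let $p_0>0$ be small, depending on $f$ and $\kappa$. Put
$$r_0=\frac{p_0}{10\ell},\qquad\sigma_0=p_0^2,\qquad p_*=p_0+\frac{ir_0}4,\qquad D(r)=\{|I-p_0|<r\}.$$
On $D(r_0)$ we have $|N''/N''(p_0)-1|\le1/2$. In particular $N'$ is univalent there.

For $r_0/2\le r\le r_0$ and $\sigma\le\sigma_0$, call $N+R$ *$(r,\sigma)$-admissible* if:

- $R$ is real, holomorphic, and bounded by $\epsilon=\sigma^\kappa$ for $I\in D(r)$ and $|\operatorname{Im}\theta|,|\operatorname{Im}\tau|<\sigma$;
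- $\alpha_{N+R}=N$ near $p_*$.

Our Hamiltonian $K$ is $(r_0,\sigma_0)$-admissible. We write $X\preceq Y$ for $X\le\sigma^{-C}Y$, where $C$ depends only on $\ell$, and in particular not on $\kappa$.

**Lemma 8.** *If $\kappa$ is large and $r-4\sigma\ge r_0/2$, every $(r,\sigma)$-admissible Hamiltonian is conjugate to an $(r-4\sigma,\sigma/4)$-admissible one. The conjugacy is a real, time-periodic Hamiltonian map, holomorphic on the smaller domain and at distance $\preceq\epsilon$ from the identity.*

*Proof.* Let $p\in D(r-\sigma)$ and $y=|\operatorname{Im}p|$. Then $|\operatorname{Im}N'(p)|\ge\sigma^\ell y$. Apply §4.1 with $\varrho=\sigma$ and with the norm of width $\sigma/2$, in which $\|R\|\le C\sigma^{-2}\epsilon$. Condition (13) holds for
$$y\ge y_0:=\sigma^{-\ell-2}\epsilon^{1/2}.$$
The upper part of this region is connected and contains $p_*$. By analytic continuation and reality, $\alpha_{N+R}=N$ throughout the region.

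By (12), $u=u_1+u_2$, where $u_1=-\mathcal M_\nu R(\cdot,p)$ and
$$\|u_1\|\preceq\epsilon y^{-1},\qquad\|u_2\|\preceq\epsilon^2y^{-3}.$$
So, up to an error $\preceq\epsilon^3y^{-4}$, the quantity $0=\langle Q(u)\rangle$ equals $\langle R\rangle+\langle R_Iu_1\rangle+\frac12N''\langle u_1^2\rangle$. Express this in Fourier coefficients. The modes $|k|>\sigma^{-2}$ can be dropped, since $e^{-1/\sigma}\le\epsilon$. We find that
$$W(p):=\langle R\rangle-\frac12\frac{d}{dp}\sum_{k_1\ne0,\ |k|\le\sigma^{-2}}\frac{R_k(p)R_{-k}(p)}{N'(p)+k_2/k_1}$$
satisfies
$$|W(p)|\preceq\epsilon^3y^{-4}. \tag{19}$$
For $0<y<y_0$ we have $1\preceq\epsilon y^{-2}$, and (19) follows from the direct bound $|W|\preceq\epsilon+\epsilon^2y^{-2}$. So (19) holds for all non-real $p\in D(r-\sigma)$. It follows that $|\langle R\rangle|\preceq\epsilon^2y^{-4}$ there as well.

The poles of $W$ are real, at most double, and at least $c\sigma^4$ apart. Put $\delta=\sigma^5$. On a circle $|p-z|=\delta$ with real centre we have
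$$|(p-z)^2-\delta^2|=2\delta y.$$
Applying the maximum principle to $((p-z)^2-\delta^2)^4\langle R\rangle$ on such discs gives
$$|\langle R\rangle|\preceq\epsilon^2\quad\text{on }D(r-2\sigma).$$
Now let $z\in D(r-2\sigma)$ be a zero of one of the denominators in $W$, and apply the maximum principle to $(p-z)^2((p-z)^2-\delta^2)^4W$. Evaluating at $p=z$ gives
$$\frac1{2N''(z)}\sum_{\substack{0<|k|\le\sigma^{-2}\\k_1N'(z)+k_2=0}}|R_k(z)|^2\preceq\epsilon^3 .$$
So each of these values $|R_k(z)|$ is $\preceq\epsilon^{3/2}$.

For $0<|k|\le\sigma^{-2}$, let $c_k=R_k(z)$ if $k_1N'+k_2$ has a zero $z\in D(r-2\sigma)$, and let $c_k=0$ otherwise. Interpolating with $|c_k|\le\epsilon e^{-\sigma|k|}$ gives $|c_k|\preceq\epsilon^{5/4}e^{-\sigma|k|/2}$. Define
$$G=\sum_{0<|k|\le\sigma^{-2}}\frac{R_k(I)-c_k}{i(k_1N'(I)+k_2)}\,e^{i(k_1\theta+k_2\tau)}.$$
This function is real and holomorphic, and $|G|\preceq\epsilon$ for $I\in D(r-3\sigma)$ on the strip of width $\sigma/2$. On the strip of width $\sigma/3$,
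$$|R-G_\tau-N'G_\theta|\preceq\epsilon^{5/4}.$$
By Taylor's formula and Cauchy's inequalities, the time-one map of $G$ transforms $E+N+R$ into $E+N+R'$, with $|R'|\preceq\epsilon^{5/4}$ on the smaller domain. For large $\kappa$ and small $p_0$, this gives $|R'|\le(\sigma/4)^\kappa$.

Near $p_*$, both the solutions of (12) and the displacement of this map are $\preceq\epsilon$, while the uniqueness class has radius at least $\sigma^C$. By invariance, $\alpha_{N+R'}=N$ near $p_*$. ∎

### 4.4. End of the proof

Iterate Lemma 8 with $\sigma_j=4^{-j}\sigma_0$. The total loss of radius is less than $r_0/2$. The composed maps converge on $\mathbb T^2\times D(r_0/2)$ to a map that is holomorphic in $I$. By Cauchy's inequalities, for $n<\kappa-C$ they converge in $C^n$, and the limit is $O(\sigma_0^{\kappa-C-n})$-close to the identity in $C^n$.

Restricting to $\tau=0$ gives an exact area-preserving embedding $\Phi$ of the real annulus $|I-p_0|<r_0/2$, with $f\circ\Phi=\Phi\circ T_N$. View $\Phi$ as taking values in Cartesian coordinates. Its Fourier coefficients in $\theta$ satisfy
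$$\Phi_k(I)\,e^{\pm2\pi ikN'(I)}=(f^{\pm1}\circ\Phi)_k(I)$$
for real $I$, hence on $D(r_0/2)$. The right side is bounded uniformly in $k$. By Lemma 4, $\Phi_k$ decays exponentially in $k$, uniformly on $D(r_0/4)$. So $\Phi$ is real analytic on $|I-p_0|<r_0/4$.

As $p_0$ varies, the images of these annuli cover a punctured neighbourhood of the fixed point. On each image, $A=I\circ\Phi^{-1}$ is an analytic first integral. By exactness, and because $N'$ is strictly monotone, $2\pi A$ is at almost every point the area enclosed by the closure of the orbit. The local functions $A$ therefore agree on overlaps and do not depend on $\kappa$.

Set $A(0)=0$. Given $n$, take $\kappa$ large. In the corresponding normalized coordinates, the $C^n$ estimate shows that $A-I$ and its Cartesian derivatives of order at most $n$ are $O(I^2)$. Hence $A$ is $C^n$ at the origin for every $n$, and $A=I+o(I)$.

The isochore Morse lemma [CV] provides a smooth area-preserving chart in which a function with a non-degenerate minimum depends only on $I$. Since $2\pi A$ is the enclosed area, $A=I$ in such a chart. On each annulus $f$ is the time-$2\pi$ map of $N(A)$, so $f=T_N$ in this chart. ∎

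## 5. Proof of Corollary D

If $N'$ is not constant, $T_N$ has circles of periodic points arbitrarily close to $I=0$. We show that the two maps have no such circles. The use of periodic points to exclude integrability of polynomial maps goes back to Moser [Mo].

**(a)** Put $c=\cos2\pi\omega$. Orbits of the Hénon map satisfy
$$x_{j+1}+x_{j-1}-2cx_j=x_j^2 .$$
Every complex periodic solution has $\max|x_j|\le4$. A bounded complex affine algebraic set is finite, so there are finitely many points of each period. By Theorem B, it remains only to exclude $N=\omega I$.

If $N=\omega I$, there is a formal family of orbits $x_j=X(\theta+2\pi j\omega)$, with $X=\sum X_ke^{ik\theta}$. After shifting $\theta$ and reparametrizing the amplitude, we have $X_{\pm1}=a$, and all other $X_k$ are $O(a^2)$. The equations are
$$(2\cos2\pi k\omega-2c)\,X_k=(X^2)_k .$$
The equation for $k=1$ requires $(X^2)_1=0$. Solving the equations with $k\ne\pm1$ gives
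$$(X^2)_1=\frac{4c+1}{(1-c)(2c+1)}\,a^3+O(a^5).$$
This is nonzero unless $c=-1/4$. In that case
$$X_0=\tfrac45a^2+\tfrac{96}{125}a^4+\cdots,\qquad X_{\pm2}=-\tfrac45a^2+\tfrac{896}{375}a^4+\cdots,\qquad X_{\pm3}=-\tfrac{64}{75}a^3+\cdots,$$
so $(X^2)_1=2a(X_0+X_2)+2X_3X_{-2}+\cdots=\frac{192}{25}a^5+\cdots$. This is again nonzero. Hence $N\ne\omega I$, and $N$ diverges.

**(b)** Let $y=\psi(x)$ be the invariant graph, and let $x=h(\theta)$ linearize the dynamics on it. Put $y=\psi(x)+I/h'(\theta)$. In the area-preserving coordinates $(\theta,I)$, the standard map is
$$\big(\theta+2\pi\omega+v(\theta)I+O_2,\ I+O_2\big),\qquad v(\theta)=\frac1{h'(\theta)\,h'(\theta+2\pi\omega)}>0 .$$
Thus $2\pi N''(0)=\langle v\rangle>0$.

If $N$ converged, Corollary C(a) would give an analytic arc of periodic points. This yields analytic germs $x_1,\dots,x_n$ of one variable, not all constant, such that
$$x_{j+1}-2x_j+x_{j-1}=\lambda\sin x_j,\qquad x_{j+n}-x_j\ \text{constant}.$$
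Let $r\ge1$ be the dimension of their $\mathbb Q$-span modulo constants. Each $e^{ix_j}$ is algebraic over $\mathbb C(x_1,\dots,x_n)$. So the field generated by all the $x_j$ and $e^{ix_j}$ has transcendence degree at most $r$ over $\mathbb C$.

Ax's theorem [Ax] states that $r\ge1$ germs that are $\mathbb Q$-linearly independent modulo constants generate, together with their exponentials, a field of transcendence degree at least $r+1$. This is a contradiction, so $N$ diverges. ∎
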